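# Categorical resolutions of threefolds and of stratified schemes in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuznetsov and Lunts showed in [KL15] that in characteristic zero the perfect complexes on a projective scheme embed in a smooth and proper category glued from smooth varieties. We prove this over any perfect field for every scheme with a stratification whose strata have smooth compactifications. This settles the problem in dimension at most three, and for all fourfolds that are birational to a smooth proper variety. In higher dimensions it reduces the problem to a question about function fields.

## 1 Introduction

A categorical resolution replaces a singular scheme by a smooth category rather than a smooth variety. Kuznetsov and Lunts constructed such resolutions for arbitrary singularities in [KL15]. Efimov refined their construction in [Efi20] and proved that $\mathrm D^b(\operatorname{coh}X)$ is the quotient of a smooth and proper category by a single object, confirming a conjecture of Kontsevich. Both articles assume characteristic zero, because both proceed by induction along a resolution by blow-ups in smooth centres.

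In characteristic $p$ such resolutions are, to our knowledge, available only up to dimension two [CJS20]. Threefolds can be resolved [CP08, CP09], but the resolution is not known to be a sequence of such blow-ups. In dimension four it is not known how to resolve even the blow-up of $\mathbb P^4$ in an arbitrary ideal.

In this article we show that no resolution of $X$ is needed. It is enough to compactify the strata of $X$ separately. The compactifications need not map to $X$, and nothing is assumed about their boundaries or about how the strata meet.

**Theorem 4:**
> Let $X$ be a quasi-projective scheme over a perfect field, and suppose that $X$ has a good stratification. Then $\mathrm D^b(\operatorname{coh}X)$ has a smooth compactification $\mathcal T$ built from smooth proper varieties. If $X$ is projective then $\operatorname{Perf}X$ embeds fully faithfully in $\mathcal T$.

A stratification is good if, for example, every stratum is an open subset of a smooth proper variety. Every scheme of dimension at most three has one, reduced or not, and so does every rational fourfold. We do not settle the problem in all dimensions. What remains is to show that every function field has an extension of degree prime to $p$ with a smooth proper model.

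Section 2 contains the definitions and the results that we quote. Section 3 gives a criterion for a category to have a smooth compactification, and section 4 verifies it for coherent sheaves.

## 2 Preliminaries

Throughout, $k$ is a perfect field and all schemes are separated and of finite type over $k$. Algebras are dg algebras. Tensor products and colimits of algebras and categories are derived.

### 2.1 Smooth compactifications

By a *category* we mean a small, idempotent complete, pretriangulated dg category over $k$. Quotients and tensor products are idempotent completed. We write $\langle N\rangle$ for the thick subcategory generated by an object $N$.

**Definition** (Smooth, proper, finite type)**.** Let $\mathcal C=\operatorname{Perf}A$. Then $\mathcal C$ is *smooth* if $A$ is a perfect $A$-bimodule, and *proper* if $H^*(A)$ is finite dimensional. It is *of finite type* if $\operatorname{Fun}(\mathcal C,-)$ commutes with filtered colimits of categories.

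We use the following results of Toën and Vaquié [TV07, section 2.2].

- The category $\operatorname{Perf}A$ is of finite type if and only if $A$ is homotopically finitely presented as an algebra. Smooth and proper categories are of finite type.
- If $\mathcal C$ is smooth, then $\operatorname{Fun}(\mathcal C^{\mathrm{op}},\mathcal D)$ is the full subcategory of $\mathcal C\otimes\mathcal D$ consisting of the objects whose associated functor $\mathcal C^{\mathrm{op}}\to\operatorname{Ind}\mathcal D$ takes compact values. If $\mathcal C$ is also proper, it is all of $\mathcal C\otimes\mathcal D$.

The gluing of two smooth and proper categories along a bimodule with finite dimensional cohomology is again smooth and proper [LS14, Orl16].

**Definition** (Smooth compactification)**.** A *smooth compactification* of $\mathcal C$ is a smooth and proper category $\mathcal T$, together with an object $N$ and an equivalence $\mathcal T/\langle N\rangle\simeq\mathcal C$. It is *built from* a list of categories if $\mathcal T$ has a finite semiorthogonal decomposition with every component in that list. A variety $Y$ in such a list stands for $\operatorname{Perf}Y$.

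**Theorem 1:** *Thomason* [Tho97, theorem 2.1]
> Let $\mathcal A$ be a strictly full triangulated subcategory of an essentially small triangulated category $\mathcal B$, and suppose that every object of $\mathcal B$ is a summand of an object of $\mathcal A$. If $K_0(\mathcal A)\to K_0(\mathcal B)$ is surjective then $\mathcal A=\mathcal B$.

### 2.2 Coherent sheaves

Write $\mathrm D(X)=\mathrm D^b(\operatorname{coh}X)$ and $G_0(X)=K_0(\mathrm D(X))$. Grothendieck duality gives $\mathrm D(X)^{\mathrm{op}}\simeq\mathrm D(X)$.

Since $k$ is perfect, $\mathrm D(X)$ has a *strong generator* [Rou08, theorem 7.38]. This is an object $G$ for which there is an integer $e\ge1$ such that every object is a summand of an $e$-step extension of finite sums of shifts of $G$. Replacing $G$ by the sum of its cohomology sheaves, we may take it to be a sheaf. Moreover $\mathrm D(X)$ is smooth, and the external product is an equivalence $\mathrm D(X)\otimes\mathrm D(W)\simeq\mathrm D(X\times W)$ [Lun10, section 6].

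**Definition** (Good stratification)**.** A reduced scheme $Z$ is *good* if there are finitely many finite locally free morphisms $U_i\to Z$ such that

(a) their degrees are constant and have greatest common divisor one; and

(b) each $U_i$ is an open subscheme of a smooth proper $k$-scheme.

A *good stratification* of $X$ is a chain of reduced closed subschemes
$$\emptyset=X_0\subset X_1\subset\dots\subset X_m=X_{\mathrm{red}}$$
in which every $X_j\smallsetminus X_{j-1}$ is good.

## 3 Constructing compactifications

Efimov showed in [Efi23] that a category of finite type is Morita equivalent to one with finitely many cells exactly when the class of its diagonal bimodule is a sum of external products. This is an analogue of Wall's finiteness obstruction. We need a relative version in which the cells are parametrised by a smooth proper variety, and we prove it using Mather's mapping torus argument [Mat65].

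**Theorem 2:**
> Let $\mathcal S$ be smooth and proper, let $\mathcal C$ be smooth, and let $\Phi\colon\mathcal S\to\mathcal C$ be a functor whose image generates $\mathcal C$. Suppose that
>
> **(fin)** $\mathcal C$ is of finite type; and
>
> **(surj)** $\Phi\otimes\Phi^{\mathrm{op}}$ induces a surjection $K_0(\mathcal S\otimes\mathcal S^{\mathrm{op}})\to K_0(\mathcal C\otimes\mathcal C^{\mathrm{op}})$.
>
> Then $\mathcal C$ has a smooth compactification built from $\mathcal S$.

Write $\mathcal S=\operatorname{Perf}S$ and $A=\operatorname{REnd}(\Phi S)$. Then $\mathcal C=\operatorname{Perf}A$, and $\Phi$ is induction along a morphism $S\to A$. We work in the $\infty$-category of algebras under $S$, whose coproduct is denoted by $\sqcup$. For an $S$-bimodule $M$ let $T_S(M)$ be the tensor algebra, with its augmentation to $S$.

**Definition** (Cellular morphism)**.** Let $M$ be a perfect $S$-bimodule and $M\to B$ a morphism of $S$-bimodules to an algebra $B$. Put
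$$B/\!\!/M=B\sqcup_{T_S(M)}S.$$
A morphism of algebras is *cellular* if it is a finite composite of morphisms of the form $B\to B/\!\!/M$. An algebra $B$ is *cellular* if $S\to B$ is.

Cellular morphisms are stable under pushout.

**Lemma 3.1.** *If $B$ is cellular then $\operatorname{Perf}B$ has a smooth compactification built from $\mathcal S$.*

*Proof.* We show by induction that there is such a compactification $q\colon\mathcal T\to\operatorname{Perf}B$, with kernel $\langle N\rangle$, together with a functor $\iota\colon\mathcal S\to\mathcal T$ for which $q\iota$ is induction. This is clear for $B=S$. Assume it for $B$ and consider $B/\!\!/M$.

Regard $M$ as an endofunctor of $\mathcal S$. The morphism $M\to B$ is then a natural transformation $f\colon q\iota M\to q\iota$. The functor $\operatorname{Perf}$, from algebras under $S$ to categories under $\mathcal S$, is a left adjoint and so preserves pushouts. Hence a functor out of $\operatorname{Perf}(B/\!\!/M)$ is the same as a functor $F$ out of $\operatorname{Perf}B$ together with a nullhomotopy of $Ff$.

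We have $\operatorname{Fun}(\mathcal S,-)=\mathcal S^{\mathrm{op}}\otimes-$, and this operation preserves quotients. So $f$ is represented by a roof
$$\iota M\xleftarrow{\;w\;}H\xrightarrow{\;g\;}\iota$$
in $\operatorname{Fun}(\mathcal S,\mathcal T)$, with $qw$ invertible. Let $K\colon\mathcal S\to\mathcal T$ be the fibre of $g$.

Let $\mathcal T'$ be the gluing of $\mathcal T$ and a new copy $J\colon\mathcal S\to\mathcal T'$ of $\mathcal S$, with
$$\operatorname{RHom}(Js,t)=\operatorname{RHom}(Ks,t),\qquad \operatorname{RHom}(t,Js)=0$$
for $s\in\mathcal S$ and $t\in\mathcal T$. It is smooth, proper and built from $\mathcal S$. A functor out of $\mathcal T'$ consists of a functor $F$ out of $\mathcal T$, a functor $J'$ out of $\mathcal S$, and a natural transformation $J'\to FK$.

Let $N'$ be the sum of $N$ and the cone of the composite $J(S)\to K(S)\to H(S)$. A functor out of $\mathcal T'$ kills $N'$ exactly when $F$ kills $N$ and $J'\to FH$ is invertible. So a functor out of $\mathcal T'/\langle N'\rangle$ is a functor $F$ out of $\mathcal T/\langle N\rangle$ together with a section of $FK\to FH$. Such a section is a nullhomotopy of $Fg$, or equivalently of $Ff$. Therefore $\mathcal T'/\langle N'\rangle\simeq\operatorname{Perf}(B/\!\!/M)$, compatibly with $\iota$. □

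**Lemma 3.2.** *If $B$ is cellular then so is the fold map $B\sqcup B\to B$.*

*Proof.* We use induction on the number of cells. If $B=B_0/\!\!/M$, factor the fold map as
$$B\sqcup B\longrightarrow B\sqcup_{B_0}B\longrightarrow B.$$
The first morphism is a pushout of the fold map of $B_0$. The second is a pushout of the augmentation of $S\sqcup_{T_S(M)}S=T_S(M[1])$. □

*Proof of theorem 2.* By lemma 3.1 it suffices to show that $A$ is cellular.

The algebras $S$ and $A$ are homotopically finitely presented, the latter by (fin). So $A$ is compact among algebras under $S$. A semi-free resolution expresses $A$ as a filtered colimit of cellular algebras. Hence there are a cellular algebra $B$ and morphisms $s\colon A\to B$ and $r\colon B\to A$ with $rs\simeq\mathrm{id}$.

Let $A'$ be the mapping torus of $sr$, that is, the pushout of the fold map of $B$ along $(\mathrm{id},sr)\colon B\sqcup B\to B$. It is cellular by lemma 3.2. It is also the mapping torus of $rs\simeq\mathrm{id}_A$, because morphisms from either mapping torus to an algebra $R$ correspond to the data
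$$f\colon B\to R,\qquad g\colon A\to R,\qquad f\simeq gr,\qquad g\simeq fs.$$

Thus a morphism $A'\to R$ is a morphism $g\colon A\to R$ together with a loop at $g$. Such a loop is a lift of $g$ to the trivial square-zero extension $R^{S^1}=R\oplus R[-1]$. Equivalently, it is a morphism of $A$-bimodules $I\to R[-1]$, where $I$ is the fibre of $A\otimes_SA\to A$. It follows that
$$A'\simeq T_A(I[1]).$$

The bimodule $I$ is perfect, since $A$ and $S$ are smooth. It remains to show that the augmentation $T_A(P)\to A$ is cellular for every perfect $A$-bimodule $P$.

By (surj) and theorem 1, $P$ is a finite iterated extension of bimodules $M_A=A\otimes_SM\otimes_SA$ with $M$ perfect. No summands are needed here. Choose a triangle $M_A\to P\to P'$ in which $P'$ is a shorter such extension. Then $T_A(P)\to T_A(P')$ is a pushout of $T_A(M_A)\to A$, which is itself a pushout of $T_S(M)\to S$. Induction on the length completes the proof. □

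## 4 Categories of coherent sheaves

We now verify (fin) and (surj) for $\mathcal C=\mathrm D(X)$. In characteristic zero, [Efi20] deduces (fin) from the existence of a compactification. We argue in the opposite order, and so we need a direct proof of (fin). The stratification is used only for (surj).

### 4.1 Finiteness of $\mathrm D(X)$

We first bound the shifts that are needed to build a sheaf from a generator. Bounds of this kind are central to Neeman's article [Nee21].

**Lemma 4.1.** *Let $X$ be projective, and let $G$ be a sheaf that strongly generates $\mathrm D(X)$ in $e$ steps. Then every coherent sheaf $F$ is a summand of an $e$-step extension of finite sums of objects $G[j]$ with $|j|\le e$.*

*Proof.* Work in the derived category of quasi-coherent sheaves. Put $F'_0=F$, and let $F'_{a+1}$ be the cone of the evaluation map
$$U'_a=\bigoplus_i\operatorname{Hom}(G[-i],F'_a)\otimes G[-i]\longrightarrow F'_a.$$
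Each morphism $F'_a\to F'_{a+1}$ kills all maps from shifts of $G$. By the ghost lemma [Rou08], the composite $F\to F'_e$ is zero.

We construct objects $F_a\in\mathrm D^{\ge-a}(X)$ and morphisms $F_a\to F'_a$ with cone in degrees at least $e+1-a$, starting from $F_0=F$. Given $F_a$, the map
$$\operatorname{Hom}(G[-i],F_a)\to\operatorname{Hom}(G[-i],F'_a)$$
is bijective for $i\le e-a$, and its source is zero for $i<-a$. Let $U_a$ be the part of $U'_a$ with $i\le e-a$. It is a finite sum of objects $G[j]$ with $|j|\le e$, and its map to $F'_a$ lifts to $F_a$. The cone $F_{a+1}$ of this lift has the required properties.

The map $\operatorname{Hom}(F,F_e)\to\operatorname{Hom}(F,F'_e)$ is injective, so $F\to F_e$ is zero. Thus $F$ is a summand of the fibre of this morphism, which is an extension of $U_0,\dots,U_{e-1}$. □

The next proof expresses the compactness of an object as the vanishing of finitely many morphisms. It is similar in spirit to Ranicki's criterion for finite domination [Ran95].

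**Theorem 3:**
> If $X$ is quasi-projective then $\mathrm D(X)$ is of finite type.

*Proof.* If $\overline X$ is a projective closure of $X$, then $\mathrm D(X)$ is the quotient of $\mathrm D(\overline X)$ by the image of a generator of $\mathrm D(\overline X\smallsetminus X)$. A quotient by one object is a pushout along $\operatorname{Perf}k\to0$, and so preserves finite type. We may therefore assume that $X$ is projective, of dimension $d$. Take $G$ and $e$ as in lemma 4.1 and put $E=\operatorname{REnd}(G)$.

Let $\mathcal D_\infty=\operatorname{colim}\mathcal D_i$ be a filtered colimit of categories. The category $\mathrm D(X)$ is smooth and equivalent to its opposite, and $\mathrm D(X)\otimes-$ commutes with filtered colimits. By section 2.1 it suffices to prove the following statement.

> Let $P\in\mathrm D(X)\otimes\mathcal D_0$. If the object $P(G)$ of $\operatorname{Ind}\mathcal D_0$ becomes compact over $\mathcal D_\infty$, then it becomes compact over some $\mathcal D_i$.

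*Step 1: a filtration.* Replacing $P$ by $P\oplus P[1]$, we may assume that it is a finite twisted complex with terms $D_a\otimes E$, where $D_a\in\mathcal D_0$ and $1\le a\le r$. The components of its twisting differential lie in $\operatorname{Hom}(D_a,D_b)\otimes E$ with $a<b$. Choose $c\ge0$ such that they all lie in $\operatorname{Hom}(D_a,D_b)\otimes\tau_{\le c}E$.

For a left dg $E$-module $M$ we have $\tau_{\le c}E\cdot\tau_{\le n}M\subset\tau_{\le n+c}M$. Hence
$$V_n(M)=\bigoplus_{a=1}^rD_a\otimes\tau_{\le n+ca}M$$
is a dg submodule of $V_\infty(M)=P\otimes_EM$, and these submodules exhaust it. The construction is additive and preserves quasi-isomorphisms. We have $V_\infty(E)=P(G)$. Each $V_n(E)$ is compact, because $\tau_{\le n}E$ has finite dimensional total cohomology.

Fix an index $i$, possibly $\infty$, and regard all these objects as lying in $\operatorname{Ind}\mathcal D_i$. Fix also $L\in\mathbb N\cup\{\infty\}$ and put $W_n(M)=V_{n+L}(M)/V_n(M)$. For $n\le n'$ write
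$$M\colon n\rightsquigarrow n'$$
if the morphism $W_n(M)\to W_{n'}(M)$ is zero. This property passes to finite sums and to summands. It is preserved by decreasing $n$ or increasing $n'$. It also obeys three rules.

(a) We have $M[j]\colon n\rightsquigarrow n'$ if and only if $M\colon n+j\rightsquigarrow n'+j$.

(b) If $H^{>n}(M)=0$ then $M\colon n\rightsquigarrow n$.

(c) Let $M'\to M\to M''$ be a triangle. If $M''\colon n\rightsquigarrow n'$ and $M'\colon n'+r\rightsquigarrow n''$, then $M\colon n\rightsquigarrow n''$.

The first two are immediate. For the third we use an elementary fact: given two composable morphisms of triangles, the first zero on third terms and the second zero on first terms, the composite is zero on middle terms.

Represent the triangle in (c) by a short exact sequence. Then
$$0\to\tau_{\le n}M'\to\tau_{\le n}M\to\tau_{\le n}M''$$
is exact, and the last map has cokernel concentrated in degree $n$. The transition maps between these cokernels are therefore zero. So we have an exact sequence
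$$0\to V_n(M')\to V_n(M)\to V_n(M'')\to Q_n\to0$$
in which $Q_n\to Q_{n+r}$ is the zero map.

Let $\overline W_n$ be the cone of $W_n(M')\to W_n(M)$. The transition map by $r$ steps is zero on the fibre of $\overline W_n\to W_n(M'')$. One application of the elementary fact shows that $\overline W_n\to\overline W_{n'+r}$ is zero, and a second gives (c).

*Step 2: finitely many conditions suffice.* Let $n_0=d,n_1,\dots,n_e$ be integers such that
$$E\colon n_a+r+e\rightsquigarrow n_{a+1}-e\qquad(0\le a<e).\tag{1}$$
We claim that
$$E\colon n\rightsquigarrow n+(n_e-n_0)\qquad\text{for all }n\ge d.\tag{2}$$

By (a), every finite sum of modules $E[j]$ with $|j|\le e$ satisfies $n_a+r\rightsquigarrow n_{a+1}$. Lemma 4.1 and (c) then give
$$\operatorname{RHom}(F,G)\colon n_0+r\rightsquigarrow n_e$$
for every coherent sheaf $F$.

Let $s\ge0$. Truncating a locally free resolution of $G$ gives a triangle $K\to G\to F[s]$, where $F$ is a coherent sheaf and $K$ is a complex of vector bundles in degrees $-s+1,\dots,0$. We obtain a triangle of $E$-modules
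$$\operatorname{RHom}(F,G)[-s]\longrightarrow E\longrightarrow\operatorname{RHom}(K,G).$$
The third term has no cohomology above degree $s+d$, so it satisfies $s+n_0\rightsquigarrow s+n_0$. The first term satisfies $s+n_0+r\rightsquigarrow s+n_e$. Now (c) gives (2).

*Step 3: descent to a finite stage.* First take $i=\infty$ and $L=\infty$. By hypothesis the objects $V_\infty(E)/V_n(E)$ are compact, and their colimit is zero. So for every $n$ there is an $n'$ with $E\colon n\rightsquigarrow n'$, and we may choose integers satisfying (1). By step 2 there is a $\rho$ such that $E\colon n\rightsquigarrow n+\rho$ for all $n\ge d$.

For finite $L$, the object $V_{n+L}/V_n$ is the fibre of $V_\infty/V_n\to V_\infty/V_{n+L}$. Therefore, still over $\mathcal D_\infty$, we have
$$E\colon n\rightsquigarrow n+2\rho\qquad\text{for all }n\ge d\text{ and all finite }L.$$
The constant $\rho$ does not depend on $L$, so we may now choose
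$$n_a=d+a(2\rho+r+2e),\qquad\sigma=n_e-n_0,\qquad L=\sigma+1.$$
With these choices (1) holds over $\mathcal D_\infty$. It asserts the vanishing of $e$ morphisms between compact objects, so it already holds over some $\mathcal D_i$. By step 2, over this $\mathcal D_i$ we have $E\colon n\rightsquigarrow n+\sigma$ for all $n\ge d$.

*Step 4: compactness.* Work over $\mathcal D_i$ and write $V_n=V_n(E)$. We have shown that for $m\ge d+\sigma$ the morphism
$$V_{m+1}/V_{m-\sigma}\longrightarrow V_{m+1+\sigma}/V_m$$
is zero. This has two consequences. First, $V_{m+1}\to V_\infty$ factors through $V_m\to V_\infty$. Second, a morphism to $V_{m-\sigma}$ that becomes zero in $V_{m+1}$ is already zero in $V_m$.

Put $n=d+\sigma$ and let $D$ be compact. By descending induction, the map $\operatorname{Hom}(D,V_n)\to\operatorname{Hom}(D,V_\infty)$ is surjective, and its kernel dies in $\operatorname{Hom}(D,V_{n+\sigma})$. Thus the functor $\operatorname{Hom}(-,V_\infty)$ on $\mathcal D_i$ is the image of
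$$\operatorname{Hom}(-,V_n)\to\operatorname{Hom}(-,V_{n+\sigma}),$$
and so is finitely presented. It is also a filtered colimit of representable functors, and hence is a summand of one of them. As $\mathcal D_i$ is idempotent complete, the functor is representable. Therefore $V_\infty=P(G)$ is compact. □

### 4.2 Generating the Grothendieck group

Let $Y$ be smooth and proper and let $K\in\mathrm D(Y\times X)$. The integral transform with kernel $K$ is a functor $\Phi_K\colon\operatorname{Perf}Y\to\mathrm D(X)$. For every scheme $W$, the functor $\Phi_K\otimes\mathrm{id}$ induces a homomorphism $G_0(Y\times W)\to G_0(X\times W)$.

**Lemma 4.2.** *If $X$ has a good stratification, then there are a smooth proper scheme $Y$ and a kernel $K$ such that $G_0(Y\times W)\to G_0(X\times W)$ is surjective for every $W$.*

*Proof.* By dévissage we may assume that $X$ is reduced, and we use induction on the number $m$ of strata. Let $Z=X\smallsetminus X_{m-1}$. Choose $\pi_i\colon U_i\to Z$ as in the definition of a good scheme, with $U_i$ open in a smooth proper scheme $Y_i$.

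Let $\Gamma_i\subset Y_i\times X$ be the closure of the graph of $\pi_i$. Since $\pi_i$ is proper, the graph is closed in $Y_i\times Z$, and so it is the whole part of $\Gamma_i$ lying over $Z$. Therefore the kernel $\mathcal O_{\Gamma_i}$, followed by restriction to $Z$, induces the composite
$$G_0(Y_i\times W)\longrightarrow G_0(U_i\times W)\xrightarrow{\;\pi_{i*}\;}G_0(Z\times W).$$
The first map is surjective.

Choose integers $a_i$ with $\sum a_i\deg\pi_i=1$. The class $u=\sum a_i[\pi_{i*}\mathcal O_{U_i}]$ has rank one. It is a unit of $K_0(Z)$, because classes of rank zero are nilpotent. For $x\in G_0(Z\times W)$ the projection formula gives
$$x=\sum_ia_i\,\pi_{i*}\pi_i^*(u^{-1}x).$$
So the kernels $\mathcal O_{\Gamma_i}$ jointly give a surjection onto $G_0(Z\times W)$.

Now consider the exact sequence
$$G_0(X_{m-1}\times W)\longrightarrow G_0(X\times W)\longrightarrow G_0(Z\times W)\longrightarrow0.$$
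It shows that we may take $Y$ to be the disjoint union of the $Y_i$ and the scheme supplied by induction for $X_{m-1}$. □

**Theorem 4:**
> Let $X$ be a quasi-projective scheme over a perfect field, and suppose that $X$ has a good stratification. Then $\mathrm D^b(\operatorname{coh}X)$ has a smooth compactification $\mathcal T$ built from smooth proper varieties. If $X$ is projective then $\operatorname{Perf}X$ embeds fully faithfully in $\mathcal T$.

*Proof.* Take $Y$ and $K$ from lemma 4.2. Add to $Y$ a component $\operatorname{Spec}k$, with a generator of $\mathrm D(X)$ as its kernel. Put $\mathcal S=\operatorname{Perf}Y$, $\mathcal C=\mathrm D(X)$ and $\Phi=\Phi_K$. The image of $\Phi$ generates $\mathcal C$, and (fin) is theorem 3.

The homomorphism in (surj) factors as
$$K_0(\mathcal S\otimes\mathcal S^{\mathrm{op}})\longrightarrow K_0(\mathcal S\otimes\mathcal C^{\mathrm{op}})\longrightarrow K_0(\mathcal C\otimes\mathcal C^{\mathrm{op}}).$$
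The second map is surjective by lemma 4.2 with $W=X$, since $\mathcal C^{\mathrm{op}}\simeq\mathrm D(X)$. After passing to opposite categories, the first is surjective by the same lemma with $W=Y$. Theorem 2 now gives a smooth compactification $q\colon\mathcal T\to\mathcal C$ built from the components of $Y$.

Suppose that $X$ is projective. By the Yoneda lemma, $P\mapsto\operatorname{RHom}(P,-)$ is a fully faithful functor from $(\operatorname{Perf}X)^{\mathrm{op}}$ to $\operatorname{Fun}(\mathcal C,\operatorname{Perf}k)$. Restriction along the quotient functor $q$ embeds the latter fully faithfully in
$$\operatorname{Fun}(\mathcal T,\operatorname{Perf}k)\simeq\mathcal T^{\mathrm{op}}.$$
We obtain a fully faithful functor $\pi^*\colon\operatorname{Perf}X\to\mathcal T$ with $\operatorname{RHom}(\pi^*P,M)=\operatorname{RHom}(P,qM)$. □

**Corollary.** *Let $X$ be a quasi-projective scheme over a perfect field $k$ of characteristic $p>0$. The conclusions of theorem 4 hold in each of the following cases.*

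(a) *The dimension of $X$ is at most three.*

(b) *The dimension of $X$ is four, and each four-dimensional component of $X_{\mathrm{red}}$ is birational to a smooth proper variety. This includes all rational or ruled fourfolds, and all blow-ups of smooth projective fourfolds.*

(c) *The field is algebraically closed, and a connected solvable linear algebraic group acts on $X_{\mathrm{red}}$ with finitely many orbits. In this case $\mathcal T$ can be chosen to have a full exceptional collection.*

(d) *Every function field over $k$ of transcendence degree at most $\dim X$ has a finite extension of degree prime to $p$ with a smooth proper model.*

*Proof.* By [CP08, CP09], every variety of dimension at most three over $k$ is birational to a smooth projective variety, and so has a good dense open subset. Noetherian induction gives (a) and (b).

In case (c), each orbit is isomorphic to some $\mathbb A^a\times\mathbb G_m^b$ by [Ros63]. So $Y$ can be taken to be a disjoint union of projective spaces.

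For (d) we use Gabber's theorem [ILO14, exposé X, theorem 2.1]: for each prime $\ell\ne p$, every function field over $k$ has an extension of degree prime to $\ell$ with a smooth projective model. Together with the hypothesis, this gives finitely many extensions that have smooth proper models and whose degrees have greatest common divisor one. Over a small enough open subset of any model, they are induced by finite locally free covers that are open in those smooth proper models. Every variety of dimension at most $\dim X$ therefore has a good dense open subset, and Noetherian induction again applies. □
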